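\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\NN}{\mathcal N_n}
\newcommand{\PP}{\mathcal P}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\wt}{\widetilde}
\newcommand{\av}{\mathbf a}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Limiting Laws of Linear Eigenvalue Statistics\\
for Matrix Models with Non-Smooth or Singular Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

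\begin{abstract}
\noindent We find the asymptotic form of the Laplace transform of linear
eigenvalue statistics for unitary invariant matrix models whose potential is
merely continuous. Suppose that the equilibrium measure is supported on finitely
many intervals and that its density is positive almost everywhere on the set
where the effective potential is minimal. We show that, for test functions in
$H^s$, $s>1/2$, the centered statistic is asymptotically the sum of a Gaussian
variable and an independent discrete Gaussian one. Examples show that the
positivity condition cannot be dropped. We identify the quasiperiodic phase under
a Szeg\H{o} condition, and reach the optimal exponent $s=1/2$ under a doubling
condition. All these conditions hold for every real analytic potential, regular or
not.
\end{abstract}

\section{Introduction}

Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of an $n\times n$ Hermitian
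random matrix with the law $\mathrm{const}\cdot e^{-n\mathrm{Tr}\,V(M)}dM$. In the
global regime its spectrum is described by the linear eigenvalue statistics
\[
\NN[\varphi]=\sum_{j=1}^n\varphi(\lambda_j).
\]
Throughout the paper the potential $V:\R\to\R$ is continuous, and
$V(\lambda)\ge(2+\delta)\log|\lambda|$ for some $\delta>0$ and all large
$|\lambda|$.

The law of large numbers says that $n^{-1}\NN$ converges weakly to the equilibrium
measure $N$ \cite{Jo}. This probability measure has a compact support $\sigma$, and
the function $u(z)=\int\log|z-\mu|\,N(d\mu)$ is continuous on $\C$. After adding a
constant to $V$, the measure is characterized by \cite[Ch.~I]{ST}
\[
V_{\rm eff}:=V-2u\ge0\ \text{ on }\R,\qquad
\sigma\subset\sigma^*:=\{V_{\rm eff}=0\}.
\]
We write $\rho$ for the density of the absolutely continuous part of $N$, and
assume that
\[
\sigma=\bigcup_{l=1}^q\sigma_l,\qquad\sigma_l=[a_l,b_l],\qquad
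a_1<b_1<\dots<a_q<b_q .
\]
Put $\beta=(N(\sigma_l))_{l=1}^q$, and let $d(\lambda)$ be the distance from
$\lambda$ to the set of endpoints. Our subject is the next order, that is, the
Laplace transform
\[
Z_n[\varphi]=\E\exp\{-(\NN[\varphi]-\E\NN[\varphi])\}.
\]

For $q=1$ Johansson \cite{Jo} proved the central limit theorem. For $q\ge2$ Pastur
\cite{Pa}, following the physics paper \cite{BDE}, found that $Z_n[\varphi]$ is
asymptotically quasiperiodic in $n$ and in general not Gaussian. He assumed that $V$
is real analytic and regular, meaning that $\sigma^*=\sigma$ and
$\rho\asymp\sqrt d$, and outlined a proof based on the asymptotic formulas of
\cite{DKMVZ}. Complete proofs, the interpretation by a discrete Gaussian law, and
extensions to all $\beta$-ensembles are due to Shcherbina \cite{Sh} and to Borot and
Guionnet \cite{BG}; see also \cite{CFWW}. These works also deal with analytic
potentials satisfying regularity conditions.

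Less is known beyond this class. Bekerman, Lebl\'e and Serfaty \cite{BLS} allow
$V\in C^6$, and zeros of $\rho$ of finite order if $V$ is smoother. Their test
functions must satisfy linear constraints, which make the limit Gaussian; see also
\cite{LLW}. In the Hermitian case Breuer and Duits \cite{BD} reduce the problem to
the asymptotics of recurrence coefficients. Such asymptotics are available for
regular potentials with two Lipschitz derivatives \cite{MM}, and on one interval
under power bounds on $\rho$ \cite{To,DY}. The monograph \cite{BGG} records that
critical potentials, and minimal assumptions on $V$, remain open. As for the test
function, Johansson conjectured that finiteness of the limiting variance, an
$H^{1/2}$ condition, should suffice. The class $H^{1/2}$ has been treated for the
GUE with restrictions near the edges \cite{SW,Ko}, and $H^{1/2+\varepsilon}$ in the
bulk for Wigner matrices and Gaussian $\beta$-ensembles \cite{LS,Zh}.

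We now describe the limiting law. For a signed measure $\nu$ let
$U^\nu=-\int\log|\cdot-\mu|\,\nu(d\mu)$. Let $\gamma_l$ be the signed measure on
$\sigma$ with $\gamma_l(\sigma_m)=\delta_{lm}$ whose potential takes a constant
value $A_{lm}$ on each $\sigma_m$. Its density is $O(d^{-1/2})$. The matrix $A$ is
symmetric, and positive definite on vectors with zero sum. Set
\[
v[\varphi]=\Big(\int\varphi\,d\gamma_l\Big)_{l=1}^q,\qquad
Q(\varphi)=\sup_\nu\Big\{2\int\varphi\,d\nu-2\int U^\nu d\nu\Big\},
\]
where $\nu$ runs over signed measures on $\sigma$ with $\nu(\sigma_l)=0$ for all
$l$. Both functionals are continuous on $H^{1/2}(\R)$. For smooth $\varphi$ the
supremum is attained at a measure $\nu_\varphi$, and (see \cite{Mu})
\begin{equation}\label{split}
\varphi=2U^{\nu_\varphi}+v_l[\varphi]\ \text{ on }\sigma_l,\qquad
Q(\varphi,f)=\int f\,d\nu_\varphi ,
\end{equation}
where $Q(\cdot,\cdot)$ is the associated bilinear form. If $\xi\in\R^q$ has an
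integer sum, let $X_\xi$ be the discrete Gaussian vector
\[
\mathbf P\{X_\xi=k\}=\mathrm{const}\cdot e^{-(k-\xi)\cdot A(k-\xi)},\qquad
k\in\Z^q,\quad\textstyle\sum k_l=\sum\xi_l .
\]
We call a real Borel function $\varphi$ \emph{admissible} if
$|\varphi|\le C(1+|V|)$. It is \emph{of class $H^s$} if, in addition, it coincides
near $\sigma$ with an element of $H^s(\R)$. Our basic hypothesis is
\begin{equation}\label{Erd}
\rho>0\quad\text{almost everywhere on }\sigma^*.
\end{equation}
It requires no modulus of continuity of $V$, and $N$ may have a singular part.

\begin{theorem}\label{T1}
Assume \eqref{Erd}. There are vectors $\xi_n\in\R^q$ with sum $n$, depending only
on $V$, such that for every $\varphi$ of class $H^s$, $s>1/2$,
\begin{equation}\label{law}
\log Z_n[\varphi]=\tfrac12Q(\varphi)
+\log\E\exp\{-v[\varphi]\cdot(X_{\xi_n}-\E X_{\xi_n})\}+o(1),\qquad n\to\infty.
\end{equation}
\end{theorem}

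\begin{theorem}\label{T2}
Assume \eqref{Erd}. Suppose that $N$ is absolutely continuous, $\rho$ is bounded,
and
\begin{equation}\label{Sz}
\int_\sigma d(\lambda)^{-1/2}\log\rho(\lambda)\,d\lambda>-\infty .
\end{equation}
Then one can take $\xi_n=n\beta$. Moreover, if $\varphi$ is admissible and analytic
near $\sigma$, then
\[
\E\NN[\varphi]=n\int\varphi\,dN+v[\varphi]\cdot(\E X_{n\beta}-n\beta)+o(1).
\]
\end{theorem}

We call $N$ \emph{doubling} if $N(2I)\le CN(I)$ for all intervals $I$ centered on
$\sigma$.

\begin{theorem}\label{T3}
If \eqref{Erd} holds and $N$ is doubling, then \eqref{law} holds for every
$\varphi$ of class $H^{1/2}$.
\end{theorem}

If $V$ is real analytic, there is a real analytic function $h\not\equiv0$ such that
$N$ has the density $\pi^{-1}\max(-h,0)^{1/2}$, and $(V_{\rm eff}')^2=4h$ off
$\sigma$ \cite{DKM}. Hence $\sigma$ is a finite union of intervals,
$\sigma^*\setminus\sigma$ is finite, and $\rho$ has finitely many zeros on $\sigma$,
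each of finite order. All three theorems apply.

\begin{corollary}\label{Cor}
For every real analytic potential, \eqref{law} holds with $\xi_n=n\beta$ for all
test functions of class $H^{1/2}$.
\end{corollary}

The exponent $1/2$ cannot be lowered, because $Q$ is unbounded on $H^s$ for
$s<1/2$. Nor does \eqref{law} hold for all continuous potentials.

\begin{theorem}\label{T4}
{\rm(i)} If $N$ is doubling and $\sigma^*\setminus\sigma$ has positive measure, then
\eqref{law} fails for some smooth $\varphi$.

{\rm(ii)} There is $V\in C^1$ with $\sigma=\sigma^*=[-2,2]$, and with $N$
absolutely continuous, for which \eqref{law} fails for some smooth $\varphi$.
\end{theorem}

The right side of \eqref{law} is, up to $o(1)$,
$\int_0^1(1-s)\mathcal V(\xi_n-s\dot\xi)\,ds$. Here
$\mathcal V(\xi)=Q(\varphi)+\Var(v[\varphi]\cdot X_\xi)$, and $\dot\xi$ is the
vector with zero sum for which $2A\dot\xi-v[\varphi]$ has equal components. This is
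the form given in \cite{Pa}. The limiting laws are Gaussian exactly when
$v[\varphi]$ has equal components, which is always so if $q=1$. The formulas of
\cite{DKMVZ} persist for singular analytic $V$ with weaker remainders, so for smooth
$\varphi$ Corollary~\ref{Cor} could presumably be extracted from them. Its main
novelty is the class of test functions. We do not treat infinitely many intervals
or non-Hermitian symmetry classes, and we do not decide whether the additional
hypotheses of Theorems \ref{T2} and \ref{T3} are necessary.

No Riemann--Hilbert analysis is used. We prove instead, for the varying weights
$e^{-nV}$, an analog of the theorems of Rakhmanov, Denisov and Remling
\cite{Ra,De,Re}: the limits of the associated Jacobi matrices are reflectionless.
As in \cite{Re}, the passage to the limit is made through bounded harmonic
functions. The local input is the extremal property of the Christoffel function,
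familiar from work on universality \cite{LL}. The test polynomials come from
discretizing potentials, as in \cite{To}, and the use of harmonic measure on
$\overline\C\setminus\sigma$ goes back to Widom \cite{Wi}. From \cite{Pa} we take
the idea of integrating the variance along perturbed models.

Section 2 contains bounds on the variance and its asymptotic form. In Section 3 we
find the Laplace transform and prove Theorems \ref{T1}--\ref{T3}. Section 4 gives
the examples. The test polynomials and the estimate for doubling measures are
placed in Appendices A.1 and A.2. Constants $c,C>0$ do not depend on $n$, and $n$ is
always large.

\section{Variance of linear eigenvalue statistics}

\subsection{Generalities}

We need all the models with weights $w=e^{-nV-\chi}$, where $\chi$ is admissible.
Their expectations are denoted by $\E_\chi$, or by $\E$ when $\chi$ is understood.
Put $\|P\|^2=\int|P|^2w\,d\lambda$. Let $p_l$ be the orthonormal polynomials,
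$\psi_l=p_l\sqrt w$, and $K_n(\lambda,\mu)=\sum_{l<n}\psi_l(\lambda)\psi_l(\mu)$.
The eigenvalues form a determinantal process, whose kernel $K_n$ defines an
orthogonal projection $\Pi$. Hence
\begin{equation}\label{var}
\Var\,\NN[\varphi]=\|(1-\Pi)\varphi\Pi\|_{HS}^2
=\frac12\iint|\varphi(\lambda)-\varphi(\mu)|^2K_n^2(\lambda,\mu)\,d\lambda\,d\mu .
\end{equation}
With the recurrence coefficient $r>0$, the Christoffel--Darboux formula reads
\begin{equation}\label{CD}
(\lambda-\mu)K_n(\lambda,\mu)
=r\big(\psi_n(\lambda)\psi_{n-1}(\mu)-\psi_{n-1}(\lambda)\psi_n(\mu)\big).
\end{equation}

Let $g(z)=\int\log(z-\mu)N(d\mu)$, and write $\wt P=Pe^{-ng}$ for a polynomial $P$.
Let $\omega_\zeta$ be the harmonic measure of $\overline\C\setminus\sigma$. For
$z=x+i\eta$, $\eta>0$, put $\PP_z(\lambda)=\eta/(\pi|\lambda-z|^2)$ and
$\PP_z[f]=\int f\PP_z\,d\lambda$.

\begin{lemma}\label{mean}
Let $\deg P\le n$, let $\zeta\notin\sigma$ lie in a bounded set, and put
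$D=\dist(\zeta,\sigma)$. For every bounded function $\log W$ on $\sigma$,
\begin{equation}\label{mv}
|\wt P(\zeta)|^2\exp\int\log W\,d\omega_\zeta
\le C\int_\sigma|P|^2w\,W\frac{D}{|\lambda-\zeta|^2}\,d\lambda .
\end{equation}
Moreover, for all $\zeta\notin\sigma$,
\begin{equation}\label{mv2}
|\wt P(\zeta)|^2\le C\|P\|^2/\min(1,D).
\end{equation}
The constants depend only on $\sigma$, the bounded set, and $\sup_\sigma|\chi|$.
\end{lemma}

\begin{proof}
The function $\log|\wt P|$ is subharmonic in $\overline\C\setminus\sigma$, and
$|\wt P|^2=|P|^2we^\chi$ on $\sigma$. By Jensen's inequality, \eqref{mv} follows
from an upper bound for
\[
\int\log(D\omega_\zeta')\,d\omega_\zeta
+2\int\log(|\lambda-\zeta|/D)\,d\omega_\zeta .
\]
Comparison with the explicit harmonic measure of a single interval gives
$D\omega'_\zeta\le C(1+(D/d)^{1/2})$, which bounds the first term. Beurling's
estimate $\omega_\zeta\{|\lambda-\zeta|>t\}\le C(D/t)^{1/2}$ bounds the second.
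Taking $W=1$ and using the maximum principle near $\infty$, we get \eqref{mv2}.
\end{proof}

Fix disjoint compact intervals $U_l$ containing $\sigma_l$ in their interiors, and
let $U=\bigcup U_l$. Suppose that $\sigma^*\setminus\sigma$ has measure zero, as it
does under \eqref{Erd}. By \eqref{mv2}, outside any neighborhood of $\sigma$ we have
$K_n(\lambda,\lambda)+\psi_n^2(\lambda)\le Ce^{-nV_{\rm eff}-\chi}$. Since
$V_{\rm eff}\ge c|V|-C$, the integral of this bound over that region tends to zero
by dominated convergence. So in each of our models all eigenvalues lie in $U$ with
probability tending to one.

Therefore conditioning on this event changes $\log\E e^{-s\NN[\varphi]}$ by $o(1)$
for every $s$. These functions of $s$ are convex. For the test functions of our
theorems, and $U$ small enough, the conditioned ones have locally bounded second
derivatives by Proposition~\ref{bound} below. Hence the derivatives at $s=0$, that
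is, the means, also differ by $o(1)$. In particular, the values of $\varphi$ away
from $\sigma$ do not matter. \emph{From now on we replace $w$ by $w1_U$}, and take
$\varphi\in H^s(\R)\cap L^\infty$.

Introduce the matrix measure $M_n$ and the matrix function $\Gamma$ by
\[
M_n(d\lambda)=r\begin{pmatrix}\psi_{n-1}^2&\psi_{n-1}\psi_n\\
\psi_{n-1}\psi_n&\psi_n^2\end{pmatrix}d\lambda,\qquad
\Gamma(z)=\int\frac{M_n(d\lambda)}{\lambda-z}
-\frac12\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
The total mass of $M_n$ is $r$ times the identity, and $r\le\max_U|\lambda|$. Let
$\hat p_l(z)=\int p_lw(\lambda-z)^{-1}d\lambda$. By orthogonality,
$\int\psi_j\psi_l(\lambda-z)^{-1}d\lambda=p_j(z)\hat p_l(z)$ for $j\le l$, and by
\eqref{CD}, $r(p_{n-1}\hat p_n-p_n\hat p_{n-1})=1$. Consequently
\begin{equation}\label{det}
\det\Gamma=-\frac14,\qquad
m:=\frac{p_{n-1}}{p_n}=\frac{\Gamma_{12}+\frac12}{\Gamma_{22}},\qquad
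\hat m:=\frac{\hat p_{n-1}}{\hat p_n}=\frac{\Gamma_{12}-\frac12}{\Gamma_{22}} .
\end{equation}
We also put $G=\Gamma_{22}/r=\int\psi_n^2(\lambda-z)^{-1}d\lambda$.

For $z=x+i\eta$, $\eta>0$, let $e_z$ be the polynomial of degree less than $n$ and
of norm one with the largest positive value at $z$. This is the normalized
reproducing kernel. Define
\[
\kappa(z)=4\pi\eta\,|\wt e_z(z)|^2,\qquad
B_z(\lambda)=\frac{\lambda-\bar z}{\lambda-z},\qquad
\alpha(z)=\int B_ze_z^2\,w\,d\lambda .
\]
The quantity $\alpha$ plays the role of a reflection coefficient.

\begin{lemma}\label{id}
The following hold for any weight on $U$.
\begin{itemize}
\item[\rm(a)] $\Var\,\NN[B_z]=1-|\alpha|^2
=2\pi^2\iint\PP_z(\lambda)\PP_z(\mu)(\lambda-\mu)^2K_n^2\,d\lambda\,d\mu
=4\det\im\Gamma(z)$.
\item[\rm(b)] $|\re\,(y\cdot\Gamma(z)y)|\le|\alpha|\,|y\cdot\Gamma(z)y|$ for
$y\in\R^2$.
\item[\rm(c)] If $p$ is a real linear combination of $p_{n-1}$ and $p_n$, and
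$\psi=p\sqrt w$, then for some real $\vartheta$
\[
\kappa(z)\PP_z[\psi^2]=2|\wt p(z)|^2\big(1+\re(e^{i\vartheta}\alpha)\big).
\]
\item[\rm(d)] $\kappa(z)|G(z)|\le4\pi|\wt p_n(z)|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Among polynomials of degree less than $n$, those vanishing at $z$ form the
orthogonal complement of $e_z$. Multiplication by the unimodular function $B_z$ maps
them onto those vanishing at $\bar z$, which form the complement of $\bar e_z$. So
$(1-\Pi)B_z\Pi$ has rank at most one, and the projection of $B_ze_z$ is
$\alpha\bar e_z$. This proves the first equality. The others follow from
\eqref{var} and \eqref{CD}.

(b) Let $Y=\im\Gamma>0$ and $S=Y^{-1/2}(\re\Gamma)Y^{-1/2}$. By \eqref{det} and (a),
$\det(S+i)=-(1-|\alpha|^2)^{-1}$. Thus $S$ has zero trace and the eigenvalues
$\pm|\alpha|(1-|\alpha|^2)^{-1/2}$.

(c) By \eqref{CD}, the real and imaginary parts of $(\lambda-\bar z)e_z$ span the
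real combinations of $p_{n-1}$ and $p_n$. Hence
$p=b(\lambda-\bar z)e_z+\bar b(\lambda-z)\bar e_z$ with $b\in\C$. Then
$p(z)=2i\eta be_z(z)$ and
$\int\psi^2|\lambda-z|^{-2}d\lambda=2|b|^2+2\re(b^2\alpha)$.

(d) The polynomial $(p_n(\lambda)/p_n(z)-e_z(\lambda)/e_z(z))/(\lambda-z)$ is
orthogonal to $p_n$. Therefore
\[
G(z)=\frac{p_n(z)}{e_z(z)}\int\frac{p_ne_zw}{\lambda-z}\,d\lambda .
\]
By the Schwarz inequality the integral is at most $(|G(z)|/\eta)^{1/2}$ in modulus.
\end{proof}

\subsection{Bounds on the variance}

\begin{proposition}\label{bound}
For $s>1/2$ and any weight on $U$,
\[
\Var\,\NN[\varphi]\le C\|\varphi\|_{H^s}^2,
\]
where $C$ depends only on $s$ and $U$. If $N$ is doubling and
$w=e^{-nV-\chi}1_U$, the same holds for $s=1/2$, with $C$ depending on $V$, $U$ and
$\sup_U|\chi|$.
\end{proposition}

\begin{proof}
We may assume $s<1$. Let $I,J$ denote dyadic intervals of length at most
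$2\,\mathrm{diam}\,U$. Define a measure on $3I$ by
\[
\nu_I(d\lambda)=|I|^{-2}
\Big(\int_{3I}(\lambda-\mu)^2K_n^2(\lambda,\mu)\,d\mu\Big)d\lambda .
\]
Lemma \ref{id}(a), with $x$ the center of $I$ and $\eta=|I|$, gives
$\nu_I(3I)\le C$. Thus
\begin{equation}\label{Fro}
\nu_I(J)\le C(|J|/|I|)^\varepsilon,\qquad J\subset3I,\quad|J|\le|I|,
\end{equation}
holds with $\varepsilon=0$. In the doubling case it holds with some
$\varepsilon>0$, as we show in Appendix A.2.

Let $\varphi_I$ be the mean of $\varphi$ over $I$. In \eqref{var}, assign to each
pair $\lambda\ne\mu$ the interval $I\ni\lambda$ with $|I|/2<|\lambda-\mu|\le|I|$.
This gives $\Var\,\NN[\varphi]\le C\sum_I\int|\varphi-\varphi_I|^2d\nu_I$. Put
\[
o_J^2=|J|^{-2}\iint_{3J\times3J}|\varphi(\lambda)-\varphi(\mu)|^2d\lambda\,d\mu .
\]
Telescoping the means and using the Schwarz inequality, we get for any $\delta>0$
and almost every $\lambda\in3I$
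\[
|\varphi(\lambda)-\varphi_I|^2
\le C_\delta\sum_{J\ni\lambda,\ |J|\le|I|}o_J^2(|I|/|J|)^\delta .
\]
Integrate this with \eqref{Fro} and sum over $I$. If $\varepsilon=0$, take
$\delta=2s-1$ and obtain the bound $C\sum_Jo_J^2|J|^{1-2s}$. If $\varepsilon>0$,
take $\delta=\varepsilon/2$ and obtain the same bound with $s=1/2$. In both cases it
is at most
$C\iint|\varphi(\lambda)-\varphi(\mu)|^2|\lambda-\mu|^{-1-2s}d\lambda\,d\mu
\le C\|\varphi\|_{H^s}^2$.
\end{proof}

\subsection{Asymptotic behavior of $\psi_{n-1}$ and $\psi_n$}

We assume \eqref{Erd} from here to the end of Section 3, and take $\chi$ continuous
in this subsection. If $\deg P<n$, then $\wt P$ belongs to the Hardy space of the
upper half-plane $\C_+$, so that $4\pi\eta|\wt P(z)|^2\le\int_\R|\wt P|^2$. The next
lemma, proved in Appendix A.1, says that this inequality is almost attained.

\begin{lemma}\label{test}
For almost every $x\in\sigma$ and all $T,\varepsilon>0$ the following holds for
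large $n$. With $\eta=T/n$ and $z=x+i\eta$, there is a polynomial $P$ of degree less
than $n$ such that
\[
\int_\R|\wt P|^2d\lambda=1,\qquad
4\pi\eta|\wt P(z)|^2\ge1-e^{-4\pi\rho(x)T}-\varepsilon .
\]
\end{lemma}

\begin{proposition}\label{local}
For almost every $x\in\sigma$,
\[
\lim_{T\to\infty}\limsup_{n\to\infty}
\Big(|\kappa(x+iT/n)-e^{\chi(x)}|+|\alpha(x+iT/n)|\Big)=0 .
\]
\end{proposition}

\begin{proof}
Let $x$ be an interior point of $\sigma$ at which Lemma \ref{test} holds and $N$ has
the derivative $\rho(x)>0$. Subtracting a constant, we assume $\chi(x)=0$. Put
$\eta=T/n$ and $z=x+i\eta$.

We have $\log|\wt e_z(z)|^2\le\PP_z[\log|\wt e_z|^2]$. By \eqref{mv2} the part of
this integral outside $\sigma$ is at most $C\eta$. On $\sigma$ write
\[
\log|\wt e_z|^2=\log(|e_z|^2w/\PP_z)+\log\PP_z+\chi .
\]
Apply Jensen's inequality to the first term, and use
$\PP_z[\log\PP_z]=-\log(4\pi\eta)$ for the second. The result is
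$\kappa(z)\le1+o(1)$.

Now take $\varepsilon=e^{-4\pi\rho(x)T}$ in Lemma \ref{test}, and normalize $P$ so
that $\wt P(z)>0$. The normalized reproducing kernel of the Hardy space is
$s_z(\lambda)=i(\eta/\pi)^{1/2}(\lambda-\bar z)^{-1}$. So
$\|\wt P-s_z\|_{L^2(\R)}^2\le4\varepsilon$. The function $we^{2nu}$ is bounded, and
equals $e^{-\chi}$ near $x$. Also
$g(\lambda+i0)=u(\lambda)+i\pi N((\lambda,\infty))$. Hence, in $L^2(\R)$,
\[
P\sqrt w=s_z\,e^{i\pi nN((\lambda,\infty))}+O(\varepsilon^{1/2})+o(1).
\]
In particular $\|P\|=1+O(\varepsilon^{1/2})+o(1)$, which gives
$\kappa(z)\ge1-O(\varepsilon^{1/2})-o(1)$.

The scalar product of $P$ with $e_z$ has modulus
$|P(z)|/e_z(z)\ge(1-2\varepsilon)^{1/2}-o(1)$. So $e_z$ differs from a unimodular
multiple of $P$ by $O(\varepsilon^{1/4})+o(1)$ in norm. Since $B_zs_z^2=-\PP_z$,
\[
|\alpha(z)|\le\big|\PP_z[e^{2\pi inN((\cdot,\infty))}]\big|
+O(\varepsilon^{1/4})+o(1).
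\]
The first term tends to $e^{-2\pi\rho(x)T}$ as $n\to\infty$. It remains to let
$T\to\infty$.
\end{proof}

Every sequence of $n$ has a subsequence along which $M_n$ converges weakly to a
matrix measure $M$. By \eqref{mv2}, as in Section 2.1, $M$ is supported on $\sigma$.
We keep the letters $r,\Gamma,G,m,\hat m$ for the limits. Put
$R(z)=\prod_l(z-a_l)(z-b_l)$.

\begin{proposition}\label{refl}
For every such limit, $r>0$ and $\sqrt R\,\Gamma$ is a matrix polynomial with real
coefficients. In particular, $\Gamma(\lambda+i0)$ is purely imaginary in the
interior of $\sigma$.
\end{proposition}

\begin{proof}
Let $y\in\R^2$ be such that the limit $h=y\cdot\Gamma y$ is not identically zero,
and let $h_n$ be the same function for finite $n$. For fixed $T$, the harmonic
functions $\arg h_n(\cdot+iT/n)$ take values in $[0,\pi]$ and converge to $\arg h$
in $\C_+$. Their boundary values therefore converge weakly-$*$ in $L^\infty(\R)$.
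By Lemma \ref{id}(b), Proposition \ref{local} and Fatou's lemma, on letting
$T\to\infty$ we get
\[
\arg h(\lambda+i0)=\pi/2\quad\text{for almost every }\lambda\in\sigma .
\]
If $r$ were zero, the vector $y=(1,1)$ would give $h\equiv-1$, a contradiction. So
$r>0$, and every $y\ne0$ can be used.

On each component of $\R\setminus\sigma$ the function $h$ is real and increasing.
There its argument is $\pi$ to the left of some point and $0$ to the right of it.
The exponential representation of $h$ through its boundary argument now shows that
$h\sqrt R$ is a real polynomial. Polarization in $y$ completes the proof.
\end{proof}

\subsection{Asymptotic behavior of the variance}

Let $\mathcal A$ be the space of real functions on $U$ that are analytic in a
neighborhood of $U$. It contains the indicators $1_{U_l}$.

\begin{proposition}\label{cov}
If $\chi,f,\varphi\in\mathcal A$ and $v[f]=0$, then
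$\Cov_\chi(\NN[f],\NN[\varphi])\to Q(f,\varphi)$.
\end{proposition}

\begin{proof}
It suffices to argue along a subsequence with $M_n\to M$. For symmetric matrices
put $\langle Y,Y'\rangle=Y_{11}Y'_{22}+Y_{22}Y'_{11}-2Y_{12}Y'_{12}$. By \eqref{var}
and \eqref{CD}, the covariance tends to
\[
\frac12\iint\frac{f(\lambda)-f(\mu)}{\lambda-\mu}\,
\frac{\varphi(\lambda)-\varphi(\mu)}{\lambda-\mu}\,
\langle M(d\lambda),M(d\mu)\rangle .
\]
Extend this form bilinearly to complex functions. By Cauchy's formula we may take
$\varphi=(\lambda-\zeta)^{-1}$ with $\zeta\notin U$. By \eqref{det}, the value of
the form on the pair $(\lambda-z)^{-1},\varphi$ is
\[
C(z)=\det\frac{\Gamma(z)-\Gamma(\zeta)}{z-\zeta}
=-\frac{\frac12+\langle\Gamma(z),\Gamma(\zeta)\rangle}{(z-\zeta)^2}.
\]
This function is analytic off $\sigma$ and vanishes at infinity. By Proposition
\ref{refl} it is $O(|R|^{-1/2})$ near $\sigma$, and
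\[
C(\lambda+i0)+C(\lambda-i0)=-(\lambda-\zeta)^{-2}=\varphi'(\lambda),\qquad
\lambda\in\sigma .
\]
Hence $C(z)=\int(\mu-z)^{-1}\nu(d\mu)$ for a measure $\nu$ on $\sigma$, and
$\varphi-2U^\nu$ is constant on each $\sigma_l$. By Cauchy's formula again, the
value of the form on the pair $f,\varphi$ is $\int f\,d\nu$. Since $v[f]=0$,
\eqref{split} gives
\[
\int f\,d\nu=\int2U^\nu d\nu_f=\int\varphi\,d\nu_f=Q(f,\varphi).\qedhere
\]
\end{proof}

\section{Limiting laws}

\subsection{Factorization of the Laplace transform}

Let $k=(\NN[1_{U_l}])_{l=1}^q$ be the vector of the numbers of eigenvalues in the
intervals $U_l$. For $\varphi\in\mathcal A$ put
$\varphi^\perp=\varphi-\sum_lv_l[\varphi]1_{U_l}$. Then
\[
v[\varphi^\perp]=0,\qquad Q(\varphi^\perp)=Q(\varphi),\qquad
\NN[\varphi]=\NN[\varphi^\perp]+v[\varphi]\cdot k .
\]
Consider $\log\E\exp\{s\NN[\varphi^\perp]+t\cdot k\}$ as a function of $s\in\R$ and
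$t\in\R^q$. Its second derivatives are covariances in perturbed models, and they are
bounded by Proposition \ref{bound}. By Proposition \ref{cov}, the second derivative
in $s$ tends to $Q(\varphi)$, and the mixed derivatives in $s$ and $t$ tend to zero.
Integrating, we obtain
\begin{equation}\label{fact}
\log\E e^{\NN[\varphi]+t\cdot k}
=\E\NN[\varphi^\perp]+\tfrac12Q(\varphi)+\log\E e^{(v[\varphi]+t)\cdot k}+o(1).
\end{equation}

\subsection{Asymptotic behavior of the Laplace transform}

Proposition \ref{bound} gives $\log\E e^{t\cdot(k-\E k)}\le C|t|^2$. Choose
$k^{(n)}\in\Z^q$ with sum $n$ at a bounded distance from $\E k$. Along a
subsequence, $k-k^{(n)}$ converges in law, with all exponential moments, to an
integer vector $X$ with zero sum. The function $L(t)=\E e^{t\cdot X}$ is entire.

\begin{proposition}\label{disc}
$X$ has the law of $X_\xi$ for some $\xi$.
\end{proposition}

\begin{proof}
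Fix $t\in\R^q$, and consider the model whose weight is multiplied by
$\exp\sum_lt_l1_{U_l}$. By Heine's formula its monic orthogonal polynomial of degree
$n$ is
\[
P_n(z)=\E\Big\{e^{t\cdot k}\prod_j(z-\lambda_j)\Big\}\Big/\E e^{t\cdot k}.
\]
Take $z>\max U$, and put $\av(z)=v[\log(z-\cdot)]$. By \eqref{fact}, $\log P_n(z)$
equals $\log L(t+\av(z))-\log L(t)+o(1)$ plus a term independent of $t$. The second
derivatives in $t$ are bounded, so this relation can be differentiated.

On the other hand, differentiating the orthogonality relations shows that
$\partial P_n/\partial t_l$ is minus the projection of $1_{U_l}P_n$ onto the
polynomials of degree less than $n$. By \eqref{CD},
\[
\frac{\partial}{\partial t_l}\log P_n(z)
=\int_{U_l}\frac{(M_n)_{12}(d\lambda)-m(z)(M_n)_{22}(d\lambda)}{\lambda-z}.
\]
Pass to a further subsequence along which $M_n\to M$ in this model, and put
$\Gamma^l(z)=\int_{\sigma_l}(\lambda-z)^{-1}M(d\lambda)$. We arrive at
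\begin{equation}\label{key}
\partial_l\log L(t+\av(z))-\partial_l\log L(t)
=\Gamma^l_{12}(z)-m(z)\Gamma^l_{22}(z).
\end{equation}

Continue both sides meromorphically from $z$ through $\C_+$, across the interior of
$\sigma_j$, and back to $z$ through the lower half-plane. Let $\mathbf e_j$ be the
coordinate vectors. Since $\re\av=-A\mathbf e_j$ on $\sigma_j$, the reflection
principle turns $\av$ into $-2A\mathbf e_j-\av$. By Proposition \ref{refl}, $\Gamma$
turns into $-\Gamma$. Hence $m$ turns into $\hat m$, and $\Gamma^l$ turns into
$\Gamma^l-2\delta_{lj}\Gamma$. As $\Gamma_{12}-\hat m\Gamma_{22}=1/2$, the right
side of \eqref{key} becomes $\Gamma^l_{12}-\hat m\Gamma^l_{22}-\delta_{lj}$.
Therefore the vector
\[
\nabla\log L(t-\av(z)-2A\mathbf e_j)+\mathbf e_j
\]
does not depend on $j$.

Since $t$ is arbitrary, $L(t+2A\mathbf b)=c_{\mathbf b}e^{t\cdot\mathbf b}L(t)$ for
every $\mathbf b=\mathbf e_i-\mathbf e_j$, with a constant $c_{\mathbf b}>0$.
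Comparing coefficients, we see that the function
$k\mapsto\mathbf P\{X=k\}e^{k\cdot Ak}$ is multiplied by a positive constant under
the shift by $\mathbf b$. These shifts generate the lattice of integer vectors with
zero sum. So this function is the exponential of an affine function.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T3}]
On the hyperplane $\sum\xi_l=n$, the map $\xi\mapsto\E X_\xi$ is the gradient of a
strictly convex function composed with a linear isomorphism. It also commutes with
lattice shifts. Hence it is a homeomorphism, and we define $\xi_n$ by
\[
\E X_{\xi_n}=\E k .
\]
Along the subsequence of Proposition \ref{disc} we have $\xi_n-k^{(n)}\to\xi$, and
\eqref{fact} gives \eqref{law} for $\varphi\in\mathcal A$. Every subsequence
contains such a subsequence, so \eqref{law} holds for $\varphi\in\mathcal A$ as
$n\to\infty$.

Let now $\varphi_0,\varphi_1\in H^s\cap L^\infty$, and put
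$\varphi_t=(1-t)\varphi_0+t\varphi_1$. Then
\[
\log Z_n[\varphi_1]-\log Z_n[\varphi_0]
=\int_0^1\!\!\int_0^1
\Cov_{t'\varphi_t}(\NN[\varphi_t],\NN[\varphi_1-\varphi_0])\,dt'\,dt .
\]
By Proposition \ref{bound} this is at most
$C(\|\varphi_0\|_{H^s}+\|\varphi_1\|_{H^s})\|\varphi_1-\varphi_0\|_{H^s}$ in
modulus. For $s=1/2$ the constant depends on the supremum norms. The right side of
\eqref{law} is continuous in $\varphi\in H^{1/2}$, uniformly in $\xi_n$. It remains
to approximate $\varphi$ by its convolutions with Gaussians, which are entire and do
not have a larger supremum norm.
\end{proof}

\subsection{The phase and the mean}

We prove Theorem \ref{T2}. Here $\chi=0$. Since $\rho$ is bounded,
\begin{equation}\label{shift}
0\le n\big(u(\lambda+i/n)-u(\lambda)\big)\le C,\qquad\lambda\in\R .
\end{equation}

\medskip\noindent\emph{Step 1: $|\wt p_n|$ near $\sigma$.}
Put $f_n=2\pi|\wt p_n|^2/|G|$. We claim that
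\begin{equation}\label{L1}
\lim_{T\to\infty}\limsup_{n\to\infty}
\int_\sigma|\log f_n(x+iT/n)|\,d(x)^{-1/2}dx=0 .
\end{equation}
Lemmas \ref{mean} and \ref{id}(d) give $\kappa/2\le f_n\le C$ at these points. By
Lemma \ref{id}(b),(c) and Proposition \ref{local}, $\limsup_n|\log f_n(x+iT/n)|$
tends to zero almost everywhere as $T\to\infty$. For $T\ge1$, Lemma \ref{test}
bounds this upper limit by $C-\log(1-e^{-4\pi\rho(x)})$, which is integrable by
\eqref{Sz}. So it suffices to show that, for fixed $T$, the negative parts of
$\log\kappa(x+iT/n)$ are uniformly integrable with respect to $d^{-1/2}dx$.

Let $\ell=\ell_n(x)$ be the least number with $N([x-\ell,x+\ell])=8/n$. Take the
polynomial $P_{nN}$ and the function $H=H_{nN}$ from Appendix A.1. Divide $P_{nN}$
by four of its linear factors that vanish in $[x-\ell,x+\ell]$, and call the result
$P$. Its degree is less than $n$. Put $z=x+iT/n$. Since the zeros of $P$ are real,
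$|P(\lambda)|\le|P(\lambda+i/n)|$. Together with \eqref{shift} and \eqref{Her} this
gives
\[
|\wt P(\lambda)|\le C_T|H(z)|\frac{n^4(1+n\ell)^4}{(1+n|\lambda-x|)^2},\qquad
|\wt P(z)|\ge|H(z)|\frac{n^4}{(T+n\ell)^4}.
\]
Thus $\kappa(z)\ge c_T(1+n\ell)^{-16}$.

Let $h=1_\sigma\log^+(1/\rho)$. Jensen's inequality on
$\sigma\cap[x-\ell/2,x+\ell/2]$ yields
\[
\log(1+n\ell)\le C+(\mathsf A_nh)(x),\qquad
(\mathsf A_nh)(x):=\frac2{\ell_n(x)}\int_{|\lambda-x|<\ell_n(x)/2}h\,d\lambda .
\]
The function $\ell_n$ is $1$-Lipschitz, and every average of $d^{-1/2}$ over a
bounded interval centered at $\lambda$ is at most $Cd(\lambda)^{-1/2}$. So the
operators $\mathsf A_n$ are uniformly bounded on $L^1(\sigma,d^{-1/2}dx)$, as well
as on $L^\infty$. Hence the functions $\mathsf A_nh$ are uniformly integrable, and
\eqref{L1} follows.

\medskip\noindent\emph{Step 2: zeros.}
Suppose that $p_n$ has $j$ zeros $x_i$ in $[x-t,x+t]$. The span of the
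corresponding polynomials $p_n/(\lambda-x_i)$ contains a space of dimension $j-1$
of polynomials of degree at most $n-2$. Gauss quadrature gives
$\|(\lambda-x)P\|\le t\|P\|$ on this space. By Chebyshev's inequality, for $t'>t$,
\[
(j-1)\big(1-(t/t')^2\big)\le\int_{|\lambda-x|<t'}K_n(\lambda,\lambda)\,d\lambda .
\]
From $|p_l(\lambda)|\le|p_l(\lambda+i/n)|$, \eqref{shift} and \eqref{mv2} we get
$K_n(\lambda,\lambda)\le C/(\dist(\lambda,\sigma)+1/n)$. Consequently:
\begin{itemize}
\item an interval of length $1/n$ contains $O(1)$ zeros;
\item there are $O(1)$ zeros at a distance between $D$ and $2D$ from $\sigma$;
\item a compact subinterval of $\R\setminus\sigma$ contains at most one zero for
large $n$.
\end{itemize}
Let $\nu_n$ be the zero counting measure of $p_n$ minus $nN$. Each moment of the
zero counting measure differs by $O(1)$ from that of
$K_n(\lambda,\lambda)d\lambda$. So $\nu_n/n\to0$ weakly, by the law of large
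numbers.

We pass to a subsequence along which $M_n$ converges, $\xi_n$ converges modulo
$\Z^q$ to some $\xi$, and the zeros that stay away from $\sigma$ converge to
finitely many points $x_i$.

\medskip\noindent\emph{Step 3: the limit of $|\wt p_n|$.}
Let $\mathfrak g$ be Green's function of $\overline\C\setminus\sigma$, let
$\eta=T/n$, and define
\[
\Lambda(\zeta)=\log\wt p_n(\infty)+\frac12\int\log|(\zeta-t)^2+\eta^2|\,\nu_n(dt).
\]
On the real line $\Lambda(\lambda)=\log|\wt p_n(\lambda+i\eta)|$. For $\zeta$ in a
compact subset of $\overline\C\setminus(\sigma\cup\{x_i\})$ we have
$\Lambda(\zeta)=\log|\wt p_n(\zeta)|+O(n\eta^2)$. The Riesz representation gives
\[
2\Lambda(\zeta)=\int_\sigma\Big(\log\frac{|G(\lambda+i\eta)|}{2\pi}
+\log f_n(\lambda+i\eta)\Big)\omega_\zeta(d\lambda)
-\int\sum_\pm\mathfrak g(t\pm i\eta,\zeta)\,\nu_n(dt).
\]

The arguments of $G(\cdot+i\eta)$ are bounded and converge weakly. By M.~Riesz's
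theorem on conjugate functions, $\log|G(\cdot+i\eta)|$ converges weakly in
$L^3(\sigma)$ to the logarithm of the modulus of the limiting $G$. Note that
$\omega_\zeta'\le Cd^{-1/2}\in L^{3/2}(\sigma)$. The term with $f_n$ is controlled
by \eqref{L1}.

In the last integral, $n\mathfrak g(t\pm i\eta,\zeta)$ converges locally uniformly
in the interior of $\sigma$ to a continuous function. Moreover,
$\mathfrak g(t\pm i\eta,\zeta)$ is at most $C\eta(d(t)+\eta)^{-1/2}$ for
$t\in\sigma$, and at most $C(d(t)+\eta)^{1/2}$ for $t$ near an endpoint outside
$\sigma$. By Step 2, the $\delta$-neighborhood of the endpoints contributes
$O(T\sqrt\delta)+o(1)$, and the rest of $\sigma$ contributes $o(1)$. Letting
$n\to\infty$, then $\delta\to0$, then $T\to\infty$, we obtain locally uniformly
\[
\log|\wt p_n(\zeta)|^2\to
\int_\sigma\log\frac{|G(\lambda+i0)|}{2\pi}\,\omega_\zeta(d\lambda)
-2\sum_i\mathfrak g(x_i,\zeta).
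\]
By Proposition \ref{refl}, $G\sqrt R$ is a polynomial. Hence, with $f=\lim f_n$,
the function $\log f$ is a finite linear combination of Green's functions. In
particular, it vanishes continuously on $\sigma$.

\medskip\noindent\emph{Step 4: comparison with the Laplace transform.}
Define
\[
\delta_n[\varphi]=\E\NN[\varphi^\perp]+v[\varphi]\cdot\xi_n-n\int\varphi\,dN,\qquad
\theta(t)=\E e^{t\cdot(X_\xi-\xi)} .
\]
Section 3.2 shows that for $\varphi\in\mathcal A$
\begin{equation}\label{unc}
\E\exp\Big\{\NN[\varphi]-n\int\varphi\,dN\Big\}
=e^{\delta_n[\varphi]}\big(e^{Q(\varphi)/2}\theta(v[\varphi])+o(1)\big).
\end{equation}
By Proposition \ref{bound} and Vitali's theorem, this extends to complex $\varphi$,
uniformly on compact families.

Take $\varphi=\log(z-\cdot)$. The left side of \eqref{unc} is then
$\wt p_n(z)/\wt p_n(\infty)$. By Step 3, the functions $\delta_n[\log|z-\cdot|]$,
which are harmonic in $\overline\C\setminus U$, converge locally uniformly away from
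isolated points. By the maximum principle they converge in all of
$\overline\C\setminus U$. The limit $\mathcal D$ vanishes at infinity. Shrinking $U$
changes $\delta_n[\varphi]$ by $o(1)$, by Section 2.1. So $\mathcal D$ extends
harmonically to $\overline\C\setminus\sigma$.

To compute $\mathcal D$ we use the formula \cite{BDS}
\[
\E\prod_j\frac{z-\lambda_j}{\zeta-\lambda_j}
=r\big(p_{n-1}(z)\hat p_n(\zeta)-p_n(z)\hat p_{n-1}(\zeta)\big)
=\frac{p_n(z)}{p_n(\zeta)}\,\Gamma_{22}(\zeta)\big(m(z)-\hat m(\zeta)\big).
\]
Divide it by the same formula with $z$ and $\zeta$ interchanged. Apply \eqref{unc}
with $\pm\varphi$, where $\varphi=\log(z-\cdot)-\log(\zeta-\cdot)$. The factors
containing $Q$ cancel, and for generic $z,\zeta\in\C_+$
\begin{equation}\label{D}
2\mathcal D(z)-2\mathcal D(\zeta)=\log\frac{f(z)}{f(\zeta)}
+\log\Big|\frac{m(z)-\hat m(\zeta)}{m(\zeta)-\hat m(z)}\Big|
-\log\Big|\frac{\theta(\av(z)-\av(\zeta))}{\theta(\av(\zeta)-\av(z))}\Big| .
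\end{equation}

Let $z$ and $\zeta$ tend to generic points of $\sigma$. The first term vanishes by
Step 3. The second vanishes because $\hat m=\bar m$ on $\sigma$, by Proposition
\ref{refl}. In the third, $\av(z)-\av(\zeta)=A\mathbf b+iy$, where $y$ is real and
$\mathbf b$ is an integer vector with zero sum. Shifting the summation index by
$\mathbf b$ shows that $|\theta(A\mathbf b+iy)|=|\theta(-A\mathbf b-iy)|$, so this
term vanishes too.

The functions $m,\hat m,\av$ continue across $\sigma$, and are meromorphic in
$\sqrt{z-e}$ at each endpoint $e$. So \eqref{D} also shows that $\mathcal D$ has at
most finitely many singularities on $\sigma$, each at most logarithmic. Elsewhere on
$\sigma$ its boundary values are constant, and
$\mathcal D(\bar z)=\mathcal D(z)$. The Phragm\'en--Lindel\"of principle gives
$\mathcal D\equiv0$.

Differentiating in $z$ and using Cauchy's formula, we get $\delta_n[\varphi]\to0$
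for all $\varphi\in\mathcal A$. This holds along the full sequence, since the limit
does not depend on the subsequence. Finally,
\[
\delta_n[1_{U_l}]=(\xi_n-n\beta)_l,\qquad
\E\NN[\varphi]-n\int\varphi\,dN
=\delta_n[\varphi]+v[\varphi]\cdot(\E X_{\xi_n}-\xi_n).
\]
Both assertions of Theorem \ref{T2} follow.\qed

\section{Potentials for which the law fails}

\begin{proof}[Proof of Theorem \ref{T4}(i)]
Here we work with the original weight on $\R$. Let $x$ be a density point of
$\sigma^*\setminus\sigma$. By \eqref{mv2}, $K_n(\lambda,\lambda)\le C$ near $x$.

On each $\sigma_l$ subtract from $nN$ a multiple of $N$, of mass in $[1,2)$, so that
an integer mass remains. Lemma \ref{cent} then provides a polynomial $P$ of degree
less than $n$ with $|\wt P(\lambda)|\le C/(1+|\lambda|)$ on $\R$ and $|\wt P|\ge c$
near $x$. Hence $K_n(\lambda,\lambda)\ge c$ on $\sigma^*$ near $x$.

Let $\varphi$ be smooth, with $1_{[x-t,x+t]}\le\varphi\le1_{[x-2t,x+2t]}$. For small
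$t$,
\[
\Var\,\NN[\varphi]=\int\varphi^2K_n(\lambda,\lambda)\,d\lambda
-\iint\varphi(\lambda)\varphi(\mu)K_n^2\,d\lambda\,d\mu\ge ct-Ct^2>0 .
\]
But $\varphi=0$ near $\sigma$. So \eqref{law} would give $Z_n[\pm\varphi]\to1$, and
the variance would tend to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}(ii)]
Let $I_0=[-2,-1]$. Choose disjoint closed intervals $I_j\subset(-1,2]$, $j\ge1$,
whose union $E$ is dense in $[-1,2]$. We require $|I_j|\le e^{-C'j}$ with a large
$C'$, and we take $\eta:=|E|^{1/2}$ small. The constants below do not depend on
$\eta$.

Let $N_j$ be the semicircle law on $I_j$, and put
$N=\sum_{j\ge0}\varepsilon_jN_j$, where $\varepsilon_j>0$, $\varepsilon_0\ge1/2$ and
$\sum\varepsilon_j=1$. Let $N^{(i)}$ be obtained from $N$ by transferring the masses
$\varepsilon_j$, $j>i$, to $N_0$. Denote its potentials by $u^{(i)}$ and $g^{(i)}$.
We choose rational $\varepsilon_1,\varepsilon_2,\dots$ and integers $n_i\to\infty$
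alternately, so that
\[
n_i\varepsilon_j\in\Z\quad(1\le j\le i),\qquad
n_i\sup|u-u^{(i)}|\le1,\qquad u\in C^1(\R).
\]
The potential $V=2u+\dist(\lambda,[-2,2])^2$ has the equilibrium measure $N$, and
$\sigma=\sigma^*=[-2,2]$. From now on $n=n_i$.

\emph{$\kappa$ is small near $[0,1]$.} Let $\|P\|=1$ and $\deg P<n$. The function
$Pe^{-ng^{(i)}}$ has no jump on $(-1,2)\setminus E$, because the masses
$n\varepsilon_j$ are integers. Its boundary values are bounded in $L^2(\sigma)$.
Apply Cauchy's formula in the disk $|\zeta-1/2|<1$, using \eqref{mv2} on the circle
and the Schwarz inequality on $E$. For $x\in[0,1]$ we get
$|\wt P(x+i\eta)|\le C(1+|E|^{1/2}/\eta)\le C$. Thus $\kappa(x+i\eta)\le C\eta$.

\emph{$\kappa$ is not small at $z_0=i+i\eta$.} Apply Lemma \ref{cent} to
$n\varepsilon_jN_j$ for $1\le j\le i$, and to the part of $nN^{(i)}$ on $I_0$ with
its mass reduced by one. The product $P$ of the resulting polynomials has degree
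$n-1$, and $|\wt P(z_0)|\ge c$. On $\R$, the error $\mathcal E$ of the $j$th factor
is at most $C$, and it is at most $2^{-j}$ outside an interval of length
$2^{j+2}|I_j|$. So including this factor changes the $L^2(\R)$ norm from $y$ to at
most $e^{2^{-j}}y+Ce^{Cj}(2^{j+2}|I_j|)^{1/2}$. For large $C'$ the norm stays
bounded. Hence $\kappa(z_0)\ge c$, and Lemma \ref{id}(d) gives
$|\wt p_n(z_0)|\ge c$.

Suppose now that \eqref{law} holds for all smooth $\varphi$. Then, for
$z=x+i\eta$,
\[
\Var\,\NN[B_z]\to Q(\re B_z)+Q(\im B_z)
=\iint_{\sigma\times\sigma}
\frac{(4-\lambda\mu)\PP_z(\lambda)\PP_z(\mu)}{\sqrt{4-\lambda^2}\sqrt{4-\mu^2}}\,
d\lambda\,d\mu .
\]
The convergence is uniform in $x\in[0,1]$ by Proposition \ref{bound}, and the limit
is close to $1$ for small $\eta$. Lemma \ref{id}(a) gives $|\alpha(z)|\le1/2$ for
large $n$. Then Lemma \ref{id}(c) gives
\[
\int_0^1|\wt p_n(x+i\eta)|^2dx\le C\eta\int_0^1\PP_{x+i\eta}[\psi_n^2]\,dx\le C\eta .
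\]
By Lemma \ref{mean}, $\int_\R\log^+|\wt p_n(x+i\eta)|(1+x^2)^{-1}dx\le C$. The
Poisson formula in $\{\im z>\eta\}$ and Jensen's inequality now yield
$|\wt p_n(z_0)|\le C\eta^c$. For small $\eta$ this contradicts the lower bound.
\end{proof}

\appendix
\section{Appendices}

\subsection{Test polynomials for a general equilibrium measure}

Fix $x\in\R$. Let $\nu$ be a positive measure of mass $|\nu|$ with compact support
and continuous potential $u_\nu=-U^\nu$. Put
\[
h(\lambda)=\tfrac12+\nu((-\infty,\lambda])-\nu((-\infty,x]).
\]
For each integer $j$ strictly inside the range of $h$ choose $t_j$ with $h(t_j)=j$,
and define
\[
P_\nu(z)=\prod_j(z-t_j),\qquad
H_\nu(z)=P_\nu(z)\exp\Big\{-\int\log(z-t)\,\nu(dt)\Big\}.
\]
Then $\deg P_\nu\le|\nu|+1$. Up to an additive constant, the boundary argument of
$H_\nu$ equals $\pi(h-j)\in[0,\pi]$ between $t_j$ and $t_{j+1}$, and likewise on the
two outer half-lines. So a unimodular multiple of $H_\nu$ has nonnegative imaginary
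part in $\C_+$. The Schwarz--Pick lemma and Kolmogorov's inequality give
\begin{equation}\label{Her}
\Big|\frac{H_\nu(z)}{H_\nu(z')}\Big|\le\frac{|z-\bar z'|^2}{\im z\,\im z'},\qquad
\PP_z[|H_\nu|^{p}]\le\frac{|H_\nu(z)|^p}{\cos(\pi p/2)}\quad(0<p<1).
\end{equation}

\begin{proof}[Proof of Lemma \ref{test}]
\emph{Splitting the measure.} Choose a compact null set $Z$ that carries almost all
of the singular part of $N$, an open set $O\supset Z$ of small measure, and a large
number $\rho_0$. Write $N=N_g+N_b+N_f$, where
\[
N_g=\min(\rho,\rho_0)1_{\R\setminus O}\,d\lambda,\qquad N_f=N|_Z .
\]
The mass of the remainder $N_b$ can be made as small as we please. The potentials
$u_g,u_b,u_f$ are upper semicontinuous and have a continuous sum, so they are
continuous.

Let $N'$ be the equilibrium measure on $\sigma$, of mass $|N_g|-3|N_b|$, in the
external field $u_g-3u_b$. Its potential $u'$ is continuous, and for a suitable
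constant $c_0$ the function
\[
\Delta=u_g-3u_b-u'-c_0
\]
is nonnegative on $\sigma$ and zero on $\supp N'$ \cite[Ch.~I]{ST}. It is harmonic
in $\overline\C\setminus\sigma$, hence nonnegative everywhere.

The theorem of de la Vall\'ee Poussin \cite[Theorem IV.4.5]{ST} states that if
$U^{\nu_1}\le U^{\nu_2}+\mathrm{const}$ in a domain where both potentials are
finite, then $\nu_2\le\nu_1$ on the set of equality. It gives $N'\le N_g$. So $N'$
has a density $\rho'\le\min(\rho,\rho_0)$, and $\int(\rho-\rho')\le4|N_b|$.
Furthermore, $\Delta$ is superharmonic in $\C\setminus(\sigma\setminus O)$. If
$Z\ne\emptyset$, then $N_b(O)>0$ by \eqref{Erd}, so $\Delta\not\equiv0$, and
therefore $\Delta>0$ on $O$.

Take a sequence of such splittings with $\rho_0\to\infty$ and with summable $|O|$
and $|N_b|$. Almost every $x\in\sigma$ has the following properties for all
sufficiently late splittings: $x\notin O$; the measures $N_b$ and $N_f$ have the
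derivative zero at $x$; the measure $N_g$ has the derivative $\rho=\rho(x)$; and
$N'$ has a derivative $\rho'=\rho'(x)>0$, which tends to $\rho$ along the sequence.
Fix such a point and a splitting. Then $\Delta(x)=0$, and $\partial_\eta\Delta
(x+i\eta)$ is $\pi$ times the Poisson integral of $N_g-3N_b-N'$. Hence
\begin{equation}\label{Del}
n\Delta(x+iT/n)\to\pi T(\rho-\rho').
\end{equation}

\emph{The polynomial.} Let $P_i,H_i$, $i=1,2,3$, be constructed as above from
$nN'$, $4nN_b$ and $nN_f$. Multiply each pair by a constant so that
$|H_i(x+i/n)|=1$. We use the variable $t=n(\lambda-x)$. In this variable the
boundary arguments converge boundedly, to $\pi$ times the fractional part of
$\rho't+1/2$ for $H_1$, and to a constant for $H_2$ and $H_3$. By continuity of
conjugation in $L^2(dt/(1+t^2))$,
\[
|H_1|\to\mathrm{const}\cdot|1+e^{2\pi i\rho't}|,\qquad|H_2|\to1,\qquad|H_3|\to1,
\]
locally in measure on $\R$ and locally uniformly in $\C_+$. The rescaled zeros
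$\tau_{j,n}$ of $P_1$ tend to $\tau_j=(j-1/2)/\rho'$.

Take a finite set $\mathcal J\subset\Z$ and a polynomial $S$ of degree at most
$|\mathcal J|-7$. Put
\[
Y_n(t)=S(t)\Big/\prod_{j\in\mathcal J}(t-\tau_{j,n}),\qquad Y=\lim Y_n,\qquad
P=e^{-nc_0'}P_1P_2P_3Y_n ,
\]
where $c_0'=-c_0$. Then $P$ is a polynomial of degree at most $n-4$, and
\begin{equation}\label{Pt}
|\wt P|=|H_1H_2H_3Y_n|\,e^{-n\Delta}.
\end{equation}

\emph{Domination.} For real $\lambda$ put $\lambda'=\lambda+i/n$. A polynomial with
real zeros is not smaller in modulus at $\lambda'$ than at $\lambda$. This gives
$|P_1Y_n|(\lambda)\le C|P_1(\lambda')|(1+|t|)^{-7}$ and
$|P_3(\lambda)|\le|P_3(\lambda')|$. It also gives
\[
|P_2(\lambda)|e^{-nu_b(\lambda)}=|H_2(\lambda)|^{1/4}|P_2(\lambda)|^{3/4}
\le|H_2(\lambda)|^{1/4}|H_2(\lambda')|^{3/4}e^{3nu_b(\lambda')}.
\]
Since $N_g$ has a bounded density, $n(u_g(\lambda')-u_g(\lambda))\le C$. Multiplying
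these bounds, we obtain
\[
|\wt P(\lambda)|\le C(1+|t|)^{-7}|H_2(\lambda)|^{1/4}\,
\big|H_1H_2^{3/4}H_3\big|(\lambda')\,
e^{n(u_f(\lambda')-u_f(\lambda)-\Delta(\lambda'))}.
\]
The exponent is bounded above. Indeed, near $Z$ we have $\Delta\ge c$, while
$u_f(\lambda')-u_f(\lambda)\to0$ uniformly. Away from $Z$ the gradient of $u_f$ is
bounded. By \eqref{Her}, $|H_i(\lambda')|\le4+t^2$. Thus
\[
|\wt P|^2\le C(1+t^2)^{-1}|H_2|^{1/2},
\]
and by \eqref{Her} the functions $|H_2|^{1/2}$ are bounded in
$L^{3/2}(dt/(1+t^2))$.

\emph{The limit.} Put $\Phi(t)=(1+e^{2\pi i\rho't})Y(t)$. The uniform integrability
just proved, together with \eqref{Pt}, $\Delta\ge0$ and \eqref{Del}, gives
\[
\liminf_{n\to\infty}\frac{4\pi\eta|\wt P(z)|^2}{\int|\wt P|^2d\lambda}
\ge e^{-2\pi T(\rho-\rho')}\,\frac{4\pi T|\Phi(iT)|^2}{\int|\Phi|^2dt}.
\]
The functions $(1+e^{2\pi i\rho't})/(t-\tau_j)$ have equal norms and form an
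orthogonal basis of the space of $L^2$ functions with spectrum in $[0,2\pi\rho']$.
Our functions $\Phi$ are their finite combinations whose coefficients $c_j$ satisfy
$\sum c_j\tau_j^i=0$ for $0\le i\le5$. These combinations are dense, because no
nonzero polynomial in $j$ is square summable. So the supremum of the last fraction
is $1-e^{-4\pi\rho'T}$. Choosing the splitting with $\rho'$ close to $\rho$
completes the proof.
\end{proof}

\subsection{Doubling measures}

We prove \eqref{Fro} with $\varepsilon>0$. If $\nu$ is a doubling measure on an
interval, there are $c_1,c_2>0$ such that for subintervals $J\subset I$
\begin{equation}\label{dbl}
c(|J|/|I|)^{c_1}\le\nu(J)/\nu(I)\le C(|J|/|I|)^{c_2}.
\end{equation}
The following discretization is of a standard type; cf.\ \cite{To}.

\begin{lemma}\label{cent}
Let $\nu$ be a doubling measure of integer mass on an interval. Cut the interval
into cells $J_j$ of mass one, let $P$ be the monic polynomial vanishing at their
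centers of mass, and put $\mathcal E=\log|P|-u_\nu$. Then $\mathcal E\le C$ on $\R$.
If $\dist(z,J_j)\ge|J_j|$ for all $j$, then
\[
|\mathcal E(z)|\le\sum_j\frac{|J_j|^2}{\dist(z,J_j)^2}\le C .
\]
The constants depend only on the doubling constant.
\end{lemma}

\begin{proof}
By Taylor's formula, a cell with $\dist(z,J_j)\ge|J_j|$ contributes at most
$|J_j|^2/\dist(z,J_j)^2$ to $|\mathcal E(z)|$. By \eqref{dbl} the number of the
other cells is bounded, and each of them contributes at most $C$ to
$\mathcal E(z)$.

To bound the sum we may replace $z$ by the nearest point of the interval, which lies
in some cell $J_0$. A cell at a distance $s\ge|J_j|$ from this point satisfies
$s\ge c|J_0|$ and $|J_j|/s\le C(|J_0|/s)^{c_2/c_1}$, again by \eqref{dbl}. The sum
of the ratios $|J_j|/s$ over a dyadic range of $s$ is bounded. So the sum of their
squares over all the ranges is bounded by a geometric series.
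\end{proof}

Let $N$ be doubling. Below the constants may depend on $\sup_U|\chi|$.

\begin{lemma}\label{kap}
There is $m_0$ with the following property. If $I'\subset\sigma$ is an interval with
center $x'$ and length $\eta$, and $nN(I')\ge m_0$, then $\kappa(x'+i\eta)\ge c$.
\end{lemma}

\begin{proof}
Subtract from $nN$ the probability measure $\nu_0=N|_{I'}/N(I')$. Then subtract on
each $\sigma_l$ a multiple of $N$ of mass less than one, so that an integer mass
remains. The resulting measure is comparable with $nN$. Lemma \ref{cent}, applied on
each $\sigma_l$, gives a polynomial $P$ of degree less than $n$.

By \eqref{dbl}, $|\wt P(\lambda)|\le Ce^{-u_{\nu_0}(\lambda)}\le
C/(\eta+|\lambda-x'|)$ on $\R$. A cell with $\dist(x'+i\eta,J_j)<|J_j|$ would
satisfy $I'\subset5J_j$, which is impossible for large $m_0$. Hence
$|\wt P(x'+i\eta)|\ge c/\eta$, while $\|P\|^2\le C/\eta$.
\end{proof}

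Fix $x$ in a bounded set. Let $\ell$ be the least number with
$N([x-\ell,x+\ell])=m_1/n$, where $m_1$ is a large constant. For $p$ and $\psi$ as
in Lemma \ref{id}(c), put
\[
\Phi(\eta)=\eta\,\PP_{x+i\eta}[\psi^2].
\]
The function $\Phi$ increases, and $\Phi(\eta)/\eta^2$ decreases.

\medskip\noindent\emph{Large scales.} Let
$4\ell\le\eta\le\frac13\min_l|\sigma_l|$. There is an interval $I'\subset\sigma$ of
length $\eta$ whose points are at distances between $\eta/4$ and $3\eta$ from $x$.
By doubling, $nN(I')\ge cm_1\ge m_0$. Let $x'$ be its center and $z'=x'+i\eta$.
Lemmas \ref{kap} and \ref{id}(c) give $\PP_{z'}[\psi^2]\le C|\wt p(z')|^2$. Apply
\eqref{mv} with $W=b>1$ on $I'$ and $W=1$ elsewhere. Since
$\omega_{z'}(I')\ge\PP_{z'}[1_{I'}]\ge1/4$,
\[
b^{1/4}\PP_{z'}[\psi^2]\le C\big(\PP_{z'}[\psi^2]+b\,\PP_{z'}[\psi^21_{I'}]\big).
\]
Taking for $b$ a large constant, we get $\int_{I'}\psi^2\ge c\Phi(\eta)$. Since
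$\Phi(2\eta)-\Phi(\eta)\ge c\int_{I'}\psi^2$, it follows that
\begin{equation}\label{grow}
\Phi(2\eta)\ge(1+c)\Phi(\eta).
\end{equation}

\medskip\noindent\emph{Small scales.} Let $|\lambda-x|\le\ell/4$. Subharmonicity of
$\log|p|$ gives
\[
\log|\wt p(\lambda)|\le\frac1{2\pi}\int_0^{2\pi}
\log|\wt p(\lambda+\tfrac14\ell e^{i\vartheta})|\,d\vartheta
+n\int\log^+\frac{\ell}{4|\lambda-\mu|}\,N(d\mu).
\]
The last term is bounded by \eqref{dbl}. For $\zeta$ on the circle, \eqref{mv} gives
$|\wt p(\zeta)|^2\le C(\ell/|\im\zeta|)\PP_{x+i\ell}[\psi^2]$. Hence
\begin{equation}\label{pt}
\psi^2(\lambda)\le C\,\PP_{x+i\ell}[\psi^2],\qquad|\lambda-x|\le\ell/4 .
\end{equation}
In particular, $\Phi(\eta)\le C(\eta/\ell)\Phi(\ell)$ for $\eta\le\ell$. Together
with \eqref{grow} this gives some $\varepsilon\in(0,1]$ such that
\begin{equation}\label{pow}
\Phi(\eta)\le C(\eta/\eta')^\varepsilon\Phi(\eta'),\qquad
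\eta\le\eta',\quad\ell/16\le\eta'\le C .
\end{equation}

\medskip\noindent\emph{Proof of \eqref{Fro}.} Let $x$ be the center of $J$. By
\eqref{CD}, for each $\mu$ the function
$\psi(\lambda)=(\lambda-\mu)K_n(\lambda,\mu)$ is of the kind just considered.

If $|I|\ge\ell/16$, then \eqref{pow} gives
\[
\int_J\psi^2\,d\lambda\le C\Phi(|J|)
\le C(|J|/|I|)^\varepsilon|I|\,\PP_{x+i|I|}[\psi^2].
\]
Integrating over $\mu\in3I$ and using Lemma \ref{id}(a) at $z=x+i|I|$, we obtain
\eqref{Fro}.

If $|I|<\ell/16$, apply \eqref{pt} in both variables, and then Lemma \ref{id}(a) at
$z=x+i\ell$. This shows that $(\lambda-\mu)^2K_n^2\le C$ on $3I\times3I$. Hence
$\nu_I(J)\le C|J|/|I|$.\qed

\begin{thebibliography}{99}
\small

\bibitem{BDS} Baik, J., Deift, P., and Strahov, E., ``Products and ratios of
characteristic polynomials of random Hermitian matrices'', J. Math. Phys.
\textbf{44}, 3657--3670 (2003).

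\bibitem{BLS} Bekerman, F., Lebl\'e, T., and Serfaty, S., ``CLT for fluctuations of
$\beta$-ensembles with general potential'', Electron. J. Probab. \textbf{23} (2018);
arXiv:1706.09663.

\bibitem{BDE} Bonnet, G., David, F., and Eynard, B., ``Breakdown of universality in
multi-cut matrix models'', J. Phys. A \textbf{33}, 6739--6768 (2000).

\bibitem{BGG} Borot, G., Gorin, V., and Guionnet, A., ``Macroscopic asymptotics in
discrete beta-ensembles and random tilings'', arXiv:2601.16377.

\bibitem{BG} Borot, G., and Guionnet, A., ``Asymptotic expansion of matrix models in
the multi-cut regime'', Forum Math. Sigma \textbf{12} (2024).

\bibitem{BD} Breuer, J., and Duits, M., ``Central limit theorems for biorthogonal
ensembles and asymptotics of recurrence coefficients'', J. Amer. Math. Soc.
\textbf{30}, 27--66 (2017).

\bibitem{CFWW} Charlier, C., Fahs, B., Webb, C., and Wong, M. D., ``Asymptotics of
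Hankel determinants with a multi-cut regular potential and Fisher--Hartwig
singularities'', arXiv:2111.08395.

\bibitem{DKM} Deift, P., Kriecherbauer, T., and McLaughlin, K., ``New results on the
equilibrium measure for logarithmic potentials in the presence of an external
field'', J. Approx. Theory \textbf{95}, 388--475 (1998).

\bibitem{DKMVZ} Deift, P., Kriecherbauer, T., McLaughlin, K., Venakides, S., and
Zhou, X., ``Uniform asymptotics for polynomials orthogonal with respect to varying
exponential weights and applications to universality questions in random matrix
theory'', Comm. Pure Appl. Math. \textbf{52}, 1335--1425 (1999).

\bibitem{De} Denisov, S. A., ``On Rakhmanov's theorem for Jacobi matrices'', Proc.
Amer. Math. Soc. \textbf{132}, 847--852 (2004).

\bibitem{DY} Denisov, S. A., and Yattselev, M. L., ``Asymptotics of polynomials
orthogonal on an interval with varying weights'', arXiv:2608.05236.

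\bibitem{Jo} Johansson, K., ``On fluctuations of eigenvalues of random Hermitian
matrices'', Duke Math. J. \textbf{91}, 151--204 (1998).

\bibitem{Ko} Kopel, P., ``Regularity conditions for convergence of linear statistics
of GUE'', arXiv:1510.02988.

\bibitem{LLW} Lambert, G., Ledoux, M., and Webb, C., ``Quantitative normal
approximation of linear statistics of $\beta$-ensembles'', Ann. Probab. \textbf{47},
2619--2685 (2019).

\bibitem{LS} Landon, B., and Sosoe, P., ``Almost-optimal bulk regularity conditions
in the CLT for Wigner matrices'', arXiv:2204.03419.

\bibitem{LL} Levin, E., and Lubinsky, D. S., ``Universality in measure in the bulk
for varying weights'', Michigan Math. J. \textbf{65}, 833--854 (2016).

\bibitem{MM} McLaughlin, K., and Miller, P. D., ``The $\bar\partial$ steepest
descent method for orthogonal polynomials on the real line with varying weights'',
Int. Math. Res. Not. (2008); arXiv:0805.1980.

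\bibitem{Mu} Muskhelishvili, N. I., \emph{Singular Integral Equations} (Groningen,
Noordhoff, 1953).

\bibitem{Pa} Pastur, L., ``Limiting laws of linear eigenvalue statistics for unitary
invariant matrix models'', arXiv:math/0608719.

\bibitem{Ra} Rakhmanov, E. A., ``On the asymptotics of the ratio of orthogonal
polynomials. II'', Math. USSR Sb. \textbf{46}, 105--117 (1983).

\bibitem{Re} Remling, C., ``The absolutely continuous spectrum of Jacobi matrices'',
Ann. of Math. \textbf{174}, 125--171 (2011).

\bibitem{ST} Saff, E. B., and Totik, V., \emph{Logarithmic Potentials with External
Fields} (Berlin, Springer, 1997).

\bibitem{Sh} Shcherbina, M., ``Fluctuations of linear eigenvalue statistics of
$\beta$ matrix models in the multi-cut regime'', J. Stat. Phys. \textbf{151},
1004--1034 (2013).

\bibitem{SW} Sosoe, P., and Wong, P., ``Regularity conditions in the CLT for linear
eigenvalue statistics of Wigner matrices'', Adv. Math. \textbf{249}, 37--87 (2013).

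\bibitem{To} Totik, V., \emph{Weighted Approximation with Varying Weight}, Lecture
Notes in Math. \textbf{1569} (Berlin, Springer, 1994).

\bibitem{Wi} Widom, H., ``Extremal polynomials associated with a system of curves in
the complex plane'', Adv. Math. \textbf{3}, 127--232 (1969).

\bibitem{Zh} Zhang, A., ``Almost-optimal bulk regularity conditions in the CLT for
G$\beta$E'', arXiv:2610.24211.

\end{thebibliography}
\end{document}
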